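\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\xistd}{\xi_{\mathrm{std}}}
\newcommand{\alphastd}{\alpha_{\mathrm{std}}}
\newcommand{\tb}{\mathit{tb}}
\newcommand{\slk}{\mathit{sl}}
\newcommand{\HFKh}{\widehat{\mathrm{HFK}}}
\newcommand{\HFh}{\widehat{\mathrm{HF}}}
\newcommand{\lam}{\widehat{\lambda}}
\newcommand{\cs}{\mathbin{\#}}
\DeclareMathOperator{\tw}{tw}

\title[Lagrangian concordances within a knot type]{Spectral GRID invariants and Lagrangian concordances within a knot type}
\author{Claude}
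\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Legendrian knots in the standard contact $\R^3$ can be smoothly isotopic and Lagrangian concordant without being Legendrian isotopic. We also show that a regular concordance between smoothly isotopic knots preserves all of their spectral GRID invariants. Together, these give Lagrangian concordant knots that no regular or decomposable concordance can join, even though smooth topology presents no obstruction.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A central problem about Legendrian knots in $(\R^3,\xistd)$ is to understand the relation
\[
  \Lambda_- \preceq \Lambda_+,
\]
which holds when the symplectization $(\R_t\times\R^3, d(e^t\alphastd))$ contains a Lagrangian concordance with negative end $\Lambda_-$ and positive end $\Lambda_+$. Chantraine \cite{Cha10} shows that Legendrian isotopic knots are related in this way, and that related knots have the same Thurston--Bennequin and rotation numbers. The problem becomes purely contact-geometric when $\Lambda_-$ and $\Lambda_+$ are smoothly isotopic, and there the first question is one of existence:
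\begin{enumerate}
  \item[(A)] Can two smoothly isotopic Legendrian knots be Lagrangian concordant without being Legendrian isotopic?
\end{enumerate}
Pairs of smoothly isotopic knots are a standard testing ground for obstructions from knot Floer homology \cite{BS21, GJ19, JPSWW23}. These obstructions rule out concordances for many such pairs, but we know of no earlier pair for which a concordance exists.

A second question concerns how concordances are built. A concordance is \emph{decomposable} if it is assembled from Legendrian isotopies, births, and pinches, and it is \emph{regular} if it is tangent to the Liouville field of a suitable Weinstein structure \cite{EGL20}. Decomposable concordances are regular, and Casals \cite{Cas26} uses sheaves to show that the converse fails. Dimitroglou Rizell and Golovko construct non-regular concordances, first between stabilized knots \cite{DG24} and then between fillable ones \cite{DG25}; see Guadagni \cite{Gua26} for an explicit construction. Golovko \cite{Gol26} finds non-decomposable concordances from a Legendrian knot to itself.\footnote{The ends of these are, of course, also joined by a trivial cylinder.} In every non-regular example known to us, the obstruction is smooth: a regular concordance is ribbon in a homotopical sense, and the example is not. This leaves the following:
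\begin{enumerate}
  \item[(B)] Suppose that $\Lambda_-\preceq\Lambda_+$, and that there is a smooth ribbon concordance from $\Lambda_-$ to $\Lambda_+$. Must there be a regular Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$?
\end{enumerate}

In this article, we show that the answer to (A) is yes and the answer to (B) is no. The obstruction comes from the GRID invariants, which form the first page of the spectral GRID invariants of Jubeir, Petkova, Schwartz, Winkeler, and Wong \cite{JPSWW23}.

\subsection{Concordances within a knot type}\label{ssec:intro-main}

Our main result addresses both questions at once, since a smooth isotopy traces out a ribbon concordance.

\begin{theorem}\label{thm:main}
Infinitely many smooth knot types contain Legendrian knots $\Lambda_-$ and $\Lambda_+$ such that
\begin{itemize}
  \item there is a Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$;
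  \item there is no regular, and hence no decomposable, Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$; and
  \item there is no Lagrangian concordance from $\Lambda_+$ to $\Lambda_-$.
\end{itemize}
In particular, $\Lambda_-$ and $\Lambda_+$ are not Legendrian isotopic.
\end{theorem}

Thus $\preceq$ is not symmetric on the representatives of a single knot type. It is not antisymmetric there either, even among fillable knots. This sharpens \cite{DG24, DG25}, where the mutually concordant knots have different smooth types.

\begin{theorem}\label{thm:mutual}
For every $N\geq 2$, there are smoothly isotopic, exactly Lagrangian fillable Legendrian knots $\Lambda_1,\dots,\Lambda_N$, no two of which are Legendrian isotopic, such that $\Lambda_i\preceq\Lambda_j$ for all $i$ and $j$.
\end{theorem}

\subsection{Obstructions}\label{ssec:intro-obstructions}

Ozsv\'ath, Szab\'o, and Thurston \cite{OST08} associate to a Legendrian knot $\Lambda$ the GRID invariants $\lam^\pm(\Lambda)\in\HFKh(-S^3,\Lambda)$. The idea of \cite{JPSWW23} is to follow these classes through the spectral sequence
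\[
  E^1(\Lambda)=\HFKh(-S^3,\Lambda)\rightrightarrows\HFh(-S^3).
\]
This yields classes $\lam^\pm_i(\Lambda)\in E^i(\Lambda)$ for $i\leq n^\pm(\Lambda)$, where $n^\pm(\Lambda)$ is the first page on which the class fails to be a cycle. Extending work of Baldwin, Lidman, and Wong \cite{BLW22}, it is proved in \cite{JPSWW23} that a decomposable cobordism from $\Lambda_-$ to $\Lambda_+$ induces a map of spectral sequences that preserves these classes. Consequently $n^\pm(\Lambda_+)\leq n^\pm(\Lambda_-)$, and vanishing passes from $\Lambda_+$ down to $\Lambda_-$.

Within a knot type, these one-sided constraints become equalities:

\begin{theorem}\label{thm:rigid}
Suppose that $\Lambda_-$ and $\Lambda_+$ are smoothly isotopic, and that there is a regular Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$. Then, for either choice of sign,
\begin{itemize}
  \item $n^\pm(\Lambda_-)=n^\pm(\Lambda_+)$; and
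  \item for each $1\leq i\leq n^\pm(\Lambda_+)$, we have $\lam^\pm_i(\Lambda_-)=0$ if and only if $\lam^\pm_i(\Lambda_+)=0$.
\end{itemize}
\end{theorem}

This change is what allows the invariants to detect non-regularity. The vanishing of $\lam^\pm$ passes downward under \emph{every} Lagrangian concordance \cite{BS21}, so that constraint alone cannot tell regular concordances from the others. The equality can.

\begin{remark}\label{rmk:credit}
Theorem~\ref{thm:rigid} is a short combination of results of Golla and Juh\'asz \cite{GJ19}, Juh\'asz and Marengon \cite{JM16}, Zemke \cite{Zem19}, and Miller and Zemke \cite{MZ21}. The dimension count in its proof goes back to \cite{Zem19}; Golovko \cite{Gol26} similarly uses the behavior of Khovanov homology under ribbon concordance. Theorem~\ref{thm:main} needs only the case $i=1$, while Example~\ref{eg:pretzel} needs $n^\pm$.
\end{remark}

\subsection{Flexibility}\label{ssec:intro-flexibility}

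The main work is to construct a concordance that violates the conclusion of Theorem~\ref{thm:rigid}. Write $S=S_+S_-$ for stabilization with both signs, and $X^{\# m}$ for the connected sum of $m$ copies of $X$.

\begin{theorem}\label{thm:flex}
There is a Legendrian knot $E$ with $\lam^+(E)\neq 0$ that has the following property. Suppose that $A_-$ and $A_+$ are smoothly concordant Legendrian knots with the same $\tb$ and $r$, and that $A_-=S(A_0)$ for some $A_0$. Then
\[
  (A_-\cs E)^{\# m}\preceq (A_+\cs E)^{\# m}
\]
for all sufficiently large $m$.
\end{theorem}

The starting point is an approximation theorem of Dimitroglou Rizell \cite{Dim24}, which produces a concordance once \emph{both} ends have been stabilized many times. That operation kills the GRID invariants of both ends. In Theorem~\ref{thm:flex}, by contrast, the positive end may have a nonzero GRID invariant.

Two observations bridge the gap. First, stabilizations are not used up by the approximation theorem, so a fixed supply of them can transform any number of connected summands. Second, there is a concordance from a stabilized unknot $V$ to a knot $E$ with $\lam^+(E)\neq0$. We use the stabilizations of the summands $A_-$ to turn each $E$ into $V$, and then those of the summands $V$ to turn each $A_-$ into $A_+$. Finally we turn each $V$ back into $E$, which removes the last stabilizations.

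\subsection{Effectiveness}\label{ssec:intro-effectiveness}

Theorem~\ref{thm:rigid} also gives new obstructions for small knots.

\begin{example}\label{eg:pretzel}
The knot $m(10_{140})$ has Legendrian representatives $\Lambda_1$, $-\Lambda_1$, and $\Lambda_2$ with equal classical invariants and with $\lam^\pm\neq0$. According to the computation in \cite[Section~1.5]{JPSWW23}, the pair $(n^+,n^-)$ takes the values
\[
  (1,\infty),\qquad(\infty,1),\qquad(1,1)
\]
on them, respectively. The inequalities of \cite{GJ19, JPSWW23} exclude decomposable concordances for four of the six ordered pairs, but they allow concordances from $\pm\Lambda_1$ to $\Lambda_2$. Theorem~\ref{thm:rigid} excludes regular concordances for all six.
\end{example}

Our methods leave two questions open:
\begin{itemize}
  \item Can the knots in Theorem~\ref{thm:main} be chosen to be fillable? In our examples, $\Lambda_-$ is stabilized.
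  \item Can a Lagrangian concordance between non-isotopic Legendrian knots be smoothly isotopic to a product? Ours pass through a simpler knot type.
\end{itemize}

\subsection{Organization}

Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:obstr}, we prove Theorem~\ref{thm:rigid}. We construct the knot $E$ in Section~\ref{sec:E}, and prove Theorems~\ref{thm:flex}, \ref{thm:main}, and~\ref{thm:mutual} in Section~\ref{sec:conc}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Legendrian knots and Lagrangian concordances}

All knots and concordances are oriented, and equalities between Legendrian knots are understood up to Legendrian isotopy. We write $U$ for the Legendrian unknot with $\tb=-1$. The stabilization $S_\pm$ lowers $\tb$ by $1$ and changes $r$ by $\pm1$. Stabilizations move freely across a connected sum \cite{EH03}:
\begin{equation}\label{eq:shift}
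  S_\pm(X)\cs Y=S_\pm(X\cs Y)=X\cs S_\pm(Y).
\end{equation}
The positive transverse push-off of $\Lambda$ has self-linking number $\slk=\tb(\Lambda)-r(\Lambda)$.

A \emph{concordance} from $K_-$ to $K_+$ is a properly embedded cylinder in the symplectization that agrees with $\R\times K_\pm$ near $t=\pm\infty$. We consider Lagrangian concordances between Legendrian knots, and symplectic concordances between transverse knots. The relation $\preceq$ is reflexive and transitive. We may work in $S^3$ or in $\R^3$, since a concordance in $\R\times S^3$ misses $\R\times\{p\}$ for some $p$.

\begin{theorem}[{\cite[Theorem~2.4]{CNS16}}]\label{thm:sat}
If $X\preceq Y$, then the Legendrian satellites satisfy $P(X)\preceq P(Y)$ for every Legendrian knot $P\subset J^1S^1$. In particular, $S_\pm X\preceq S_\pm Y$, and $X\cs Z\preceq Y\cs Z$ for every Legendrian knot $Z$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{Dim24}}]\label{thm:approx}
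Suppose that $X$ and $Y$ are Legendrian knots, and that there is a concordance from $X$ to $Y$ that is totally real for a compatible cylindrical almost complex structure. Then $S^kX\preceq S^kY$ for some $k$.
\end{theorem}

A Lagrangian concordance $L$ is \emph{regular} if the Weinstein structure of the symplectization can be homotoped so that its Liouville field is tangent to $L$. In that case, the ambient cobordism is obtained from a neighborhood of the union of $L$ and the negative boundary by attaching Weinstein handles away from $L$; see \cite{EGL20} and \cite[Section~2.1]{DG24}. Decomposable concordances are regular \cite{CET21, DG24}.

\subsection{Knot Floer homology and the GRID invariants}

We use coefficients in $\mathbb{Z}/2$. Let $(E^i(\Lambda),\delta_i)$ be the spectral sequence of the Alexander filtration, with $E^1(\Lambda)=\HFKh(-S^3,\Lambda)$. Following \cite{JPSWW23}, set $\lam_1^\pm=\lam^\pm$. If $\delta_i\lam_i^\pm=0$, let $\lam_{i+1}^\pm$ be the homology class of $\lam_i^\pm$; otherwise, stop and set $n^\pm=i$. If the process never stops, set $n^\pm=\infty$.\footnote{The \emph{tilde} flavor used in \cite{JPSWW23} differs from this one by a tensor factor, which affects neither $n^\pm$ nor the vanishing of the classes.} Reversing the orientation of $\Lambda$ interchanges the two signs.

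Baldwin, Vela-Vick, and V\'ertesi \cite{BVV13} identify $\lam^+$ with the invariant $\widehat{\mathfrak{L}}$ of \cite{LOSS09}. Their identification is induced by Heegaard moves, so it respects the spectral sequence. As in \cite{GJ19}, we use it without further comment.

\begin{theorem}\label{thm:grid}
The invariant $\lam^+$ has the following properties.
\begin{enumerate}
  \item \textup{\cite{OST08}} Its vanishing depends only on the positive transverse push-off, and so is unaffected by $S_-$. Moreover, $\lam^+(S_+\Lambda)=0$.
  \item \textup{\cite{Ver08}} If $\lam^+(X)\neq0$ and $\lam^+(Y)\neq0$, then $\lam^+(X\cs Y)\neq0$.
  \item \textup{\cite{BS21}} If $X\preceq Y$ and $\lam^+(Y)=0$, then $\lam^+(X)=0$.
  \item \textup{\cite{EH05, NOT08}} The $(2,3)$-cable of the $(2,3)$-torus knot, in the convention of \cite{EH05}, has a Legendrian representative with $\tb-r=7$, and also one with $\tb-r=3$ and $\lam^+\neq0$.
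\end{enumerate}
\end{theorem}

\subsection{Braids}

We regard the closure of a braid $\beta\in B_n$ as a transverse link. Let $\Delta^2$ be the full twist, and let $\tw(\beta)$ be the fractional Dehn twist coefficient. We need three of its standard properties \cite{Mal04}:
\begin{enumerate}
  \item[(T1)] $\tw(\Delta^2\beta)=\tw(\beta)+1$;
  \item[(T2)] $\tw(\beta)=0$ if $\beta$ lies in the subgroup $\langle\sigma_2,\dots,\sigma_{n-1}\rangle$; and
  \item[(T3)] $\tw(\beta\sigma_i\beta')\geq\tw(\beta\beta')$.
\end{enumerate}

\begin{theorem}[Plamenevskaya \cite{Pla18}]\label{thm:pla}
If the positive transverse push-off of a Legendrian knot $\Lambda$ is the closure of a braid $\beta$ with $\tw(\beta)>1$, then $\lam^+(\Lambda)\neq0$.
\end{theorem}

\section{Obstructions to regular concordances}\label{sec:obstr}

The filtered maps of \cite{JPSWW23} are combinatorial, and that paper does not identify them with the concordance maps of knot Floer homology. Since we need to know that our map is onto, we use the concordance map of Juh\'asz \cite{Juh16} instead; the passage to the higher pages then follows \cite{JPSWW23}.

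\begin{lemma}\label{lem:onto}
A regular Lagrangian concordance $L$ from $\Lambda_-$ to $\Lambda_+$ induces a morphism of spectral sequences
\[
  F_i\colon E^i(\Lambda_+)\to E^i(\Lambda_-),\qquad i\geq1,
\]
such that $F_1$ is surjective and $F_1(\lam^+(\Lambda_+))=\lam^+(\Lambda_-)$.
\end{lemma}

\begin{proof}
Decorate $L$ with two parallel arcs that run from one end to the other, and view it as a concordance from $(-S^3,\Lambda_+)$ to $(-S^3,\Lambda_-)$. Let $F_1$ be the induced map on $\HFKh$. It carries $\lam^+(\Lambda_+)$ to $\lam^+(\Lambda_-)$ by \cite[Theorem~1.3]{GJ19}. It is the first page of a morphism of spectral sequences by the main result of \cite{JM16}.

Since $L$ is regular, its exterior is built from a collar on the exterior of $\Lambda_-$ by attaching handles of index at most $2$. The exterior is connected, so any $0$-handles can be cancelled. Thus $L$ is strongly homotopy-ribbon. By \cite{MZ21}, which extends the ribbon case \cite{Zem19}, the map
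\[
  \HFKh(S^3,\Lambda_-)\to\HFKh(S^3,\Lambda_+)
\]
induced by $L$ is injective. The map $F_1$ is dual to this one \cite{JZ20}, and is therefore surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Since the two knots are smoothly isotopic, $E^1(\Lambda_+)$ and $E^1(\Lambda_-)$ have the same finite dimension. So the surjection $F_1$ of Lemma~\ref{lem:onto} is an isomorphism. Each $F_{i+1}$ is the map induced by $F_i$ on homology, so every $F_i$ is an isomorphism.

Suppose inductively that $\lam_i^+$ is defined for both knots, and that $F_i(\lam_i^+(\Lambda_+))=\lam_i^+(\Lambda_-)$. Since $F_i$ is injective, one of these classes vanishes exactly when the other does. Since $F_i$ also commutes with $\delta_i$, one is a cycle exactly when the other is. If neither is a cycle, then $n^+=i$ for both knots. If both are, then $\lam_{i+1}^+$ is defined for both knots, and $F_{i+1}$ carries one class to the other.

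This proves the theorem for the sign $+$. For the sign $-$, reverse the orientation of the concordance.
\end{proof}

\section{A concordance from a stabilized unknot}\label{sec:E}

The goal of this section is the following.

\begin{proposition}\label{prop:E}
There are Legendrian knots $V$ and $E$ such that $V=S(V_0)$ for a Legendrian unknot $V_0$, and
\[
  V\preceq E,\qquad \lam^+(E)\neq0.
\]
\end{proposition}

We first build a symplectic concordance from a braid, and then find a Lagrangian concordance close to it.

\subsection{Symplectic concordances from braids}

The next lemma is a variant of a construction due to Rudolph \cite{Rud83}; compare \cite{BO01, EG22}.

\begin{lemma}\label{lem:braid}
Let $\beta_-\in B_s$, and let $\beta_-'\in B_{s+b}$ be its split union with $b$ trivial strands. Let
\[
  \beta_+=h_1\cdots h_b\,\beta_-',
\]
where each $h_j$ is conjugate to $\sigma_1$. If the closures of $\beta_-$ and $\beta_+$ are knots, then there is a symplectic concordance from the former to the latter.
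\end{lemma}

\begin{proof}
Identify the symplectization of $S^3$ with $\C^2\setminus\{0\}$, with coordinates $(z,w)$, so that cylinders over knots become cones. Represent the closed braids $\beta_\pm$ by smooth multivalued functions $\gamma_\pm$ from the circle to $\C$. Choose a smooth surface $\Sigma\subset\C^2\setminus\{0\}$ as follows.
\begin{itemize}
  \item Over $|z|\leq1$, it is the union of the cone $w=|z|\gamma_-(\arg z)$, with its vertex removed, and $b$ disks $w=c_j$. The constants $c_j$ are distinct, and $|c_j|>\max|\gamma_-|$.
  \item Over $1\leq|z|\leq2$, it is an $(s+b)$-fold branched cover with $b$ simple branch points, whose braid monodromies are $h_1,\dots,h_b$. Near each ramification point, it is a complex curve $(w-w_0)^2=z-z_0$.
  \item Over $|z|\geq2$, it is the cone $w=|z|\gamma_+(\arg z)$.
\end{itemize}
The middle piece exists because the closed braid over $|z|=1$ is $\beta_-'$, and each $h_j$ is conjugate to the monodromy $\sigma_1$ of the local model.

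Let $\Sigma_\epsilon$ be the image of $\Sigma$ under $(z,w)\mapsto(z,\epsilon w)$. Near the ramification points, $\Sigma_\epsilon$ is complex, and hence symplectic. Outside these neighborhoods, $\Sigma$ is locally a graph $w=f(z)$. The derivative $Df$ is uniformly bounded, by homogeneity on the two cones and by compactness on the rest. On the corresponding sheet of $\Sigma_\epsilon$, the symplectic form is $1+\epsilon^2\det Df$ times the area form of the $z$-plane. Therefore $\Sigma_\epsilon$ is symplectic for small $\epsilon>0$. Near $0$ and near $\infty$, it is the cone on the transverse closure of $\beta_-$ and of $\beta_+$, respectively.

It remains to see that $\Sigma$ is a cylinder. Every component of $\Sigma$ meets the outer cone, which is connected, so $\Sigma$ is connected. The part over $|z|\leq1$ has Euler characteristic $b$, and each branch point lowers this by $1$. Thus $\Sigma$ is a connected oriented surface with two ends and $\chi(\Sigma)=0$.
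\end{proof}

\subsection{From symplectic to Lagrangian concordances}

The following is a transverse analogue of the neighborhood argument behind Theorem~\ref{thm:sat}. We include a proof for completeness.

\begin{lemma}\label{lem:symp-lag}
Suppose that $\Sigma$ is a symplectic concordance from $T_-$ to $T_+$. Then there are Legendrian knots $X_-\preceq X_+$ whose positive transverse push-offs are $T_-$ and $T_+$, respectively.
\end{lemma}

\begin{proof}
Let $N_\epsilon=S^1\times D^2_\epsilon$, with coordinates $\theta\in\R/2\pi\mathbb{Z}$ and $(\rho,\phi)$, and with the contact form $\alpha_0=d\theta+\rho^2d\phi$. We will shrink $\epsilon$ as needed. Let $Z=\R\times S^1\times\{0\}$, a symplectic cylinder in $(\R\times N_\epsilon,d(e^t\alpha_0))$.

Choose coorientation-preserving contact embeddings $f_\pm\colon N_\epsilon\to S^3$ that take the core to $T_\pm$. They lift to $\R$-equivariant embeddings $G_\pm$ of symplectizations, with
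\begin{equation}\label{eq:exact}
  G_\pm^*(e^t\alphastd)=e^t\alpha_0.
\end{equation}
We are free to choose the framing of $T_+$ induced by $f_+$. Indeed, the map
\[
  (\theta,\rho,\phi)\mapsto\bigl(\theta,\ \rho/\sqrt{1-\rho^2},\ \phi+\theta\bigr)
\]
is a contactomorphism near the core, and it changes the framing by one.

We claim that there is a symplectic embedding $G$ of $\R\times N_\epsilon$ that agrees with $G_\pm$ near $t=\pm\infty$. Fix $a\ll0\ll a'$, so that $G_-$ takes $Z\cap\{t\leq a\}$, and $G_+$ takes $Z\cap\{t\geq a'\}$, into the cylindrical ends of $\Sigma$. By \eqref{eq:exact} and Stokes' theorem, the annulus of $\Sigma$ between these images has area $2\pi(e^{a'}-e^a)$. This is also the area of $Z\cap\{a\leq t\leq a'\}$. By Moser's theorem, the two maps therefore extend to an area-preserving diffeomorphism $Z\to\Sigma$.

The maps $G_\pm$ also identify the symplectic normal bundles of $Z$ and $\Sigma$ over the two ends. The obstruction to extending this identification over the middle annulus lies in $\pi_1(\mathrm{Sp}(2,\R))\cong\mathbb{Z}$, and it vanishes for a suitable framing of $T_+$. Using tubular neighborhoods, we obtain a smooth embedding $G'$ of $\R\times N_\epsilon$ that equals $G_\pm$ near the ends, and such that the closed form
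\[
  \eta=(G')^*d(e^t\alphastd)-d(e^t\alpha_0)
\]
vanishes at every point of $Z$. Radial integration in the disks $D^2_\epsilon$ gives a primitive of $\eta$ that vanishes along $Z$ and near both ends. Moser's argument with this primitive corrects $G'$ to a symplectic embedding $G$, after shrinking $\epsilon$, and does not change it near the ends. This proves the claim.

Now choose an integer $q>\epsilon^{-2}$, and consider the curves
\[
  \ell_\rho=\{(\theta,\rho,-q\theta)\mid\theta\in S^1\}\subset N_\epsilon,
\]
on which $\alpha_0=(1-q\rho^2)\,d\theta$. The curve $\ell=\ell_{1/\sqrt q}$ is Legendrian. The curves with smaller $\rho$ form a transverse isotopy from the positive push-off of $\ell$ to the core. Hence $X_\pm=f_\pm(\ell)$ has positive push-off $T_\pm$, and $G(\R\times\ell)$ is a Lagrangian concordance from $X_-$ to $X_+$.
\end{proof}

\subsection{The knot \texorpdfstring{$E$}{E}}

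In $B_6$, let $H=\langle\sigma_2,\dots,\sigma_5\rangle$, and let $\Delta_H^2\in H$ be the full twist on the last five strands. Define the following elements of $H$:
\begin{gather*}
  J=\sigma_2\sigma_3\sigma_4\sigma_5^2\sigma_4\sigma_3\sigma_2,\\
  g_1=1,\qquad g_2=\sigma_2J,\qquad g_3=\sigma_3\sigma_2,\qquad g_4=g_3\,\sigma_4\sigma_3\sigma_2J.
\end{gather*}
Finally, let
\[
  h_j=g_j\sigma_1g_j^{-1},\qquad \beta=h_1h_2h_3h_4\,\sigma_5^{-1}.
\]

\begin{lemma}\label{lem:beta}
The closure of $\beta$ is a knot, and $\tw(\beta)\geq2$.
\end{lemma}

\begin{proof}
Since $J$ is a pure braid, the five factors of $\beta$ induce the transpositions
\[
  (1\,2),\quad(1\,3),\quad(1\,4),\quad(1\,5),\quad(5\,6).
\]
These are the edges of a tree on six vertices, so their product is a $6$-cycle.

Set $u=g_2^{-1}g_3$ and $v=g_4^{-1}\sigma_5^{-1}$, both of which lie in $H$. Then
\[
  \beta=(\sigma_1\,\underline{\sigma_2}\,J\sigma_1)\;u\;(\sigma_1\,\underline{\sigma_4\sigma_3\sigma_2}\,J\sigma_1)\;v.
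\]
By (T3), deleting the underlined letters does not increase $\tw$. Now $\sigma_1J\sigma_1=\Delta^2\Delta_H^{-2}$, which commutes with $H$. So the resulting braid is $\Delta^4\cdot\Delta_H^{-4}uv$, with $\Delta_H^{-4}uv\in H$. Its twist coefficient is $2$, by (T1) and (T2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:E}]
The braid $\sigma_5^{-1}\in B_6$ is the split union of four trivial strands with $\sigma_1^{-1}\in B_2$, whose closure is an unknot with $\slk=-3$. By Lemmas~\ref{lem:braid} and~\ref{lem:beta}, there is a symplectic concordance from this unknot to the closure of $\beta$. Let $X_-\preceq X_+$ be the Legendrian knots provided by Lemma~\ref{lem:symp-lag}, and set
\[
  V=S_-X_-,\qquad E=S_-X_+.
\]
Then $V\preceq E$ by Theorem~\ref{thm:sat}. The positive push-off of $E$ is the closure of $\beta$, so $\lam^+(E)\neq0$ by Lemma~\ref{lem:beta} and Theorem~\ref{thm:pla}.

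The knot $X_-$ is an unknot with $\tb-r=-3$. By the classification of Legendrian unknots \cite{EF09}, we have $X_-=S_+S_-^jU$ for some $j\geq0$. Thus $V=S(S_-^jU)$.
\end{proof}

\section{Constructions of concordances}\label{sec:conc}

\subsection{Stabilization}

We use Theorem~\ref{thm:approx} in the following form. For the reverse of a decomposable concordance from $U$, it appears in \cite{DG24}.

\begin{lemma}\label{lem:stab}
Suppose that $X$ and $Y$ are smoothly concordant Legendrian knots with the same $\tb$ and $r$. Then $S^kX\preceq S^kY$ for all sufficiently large $k$.
\end{lemma}

\begin{proof}
By Theorems~\ref{thm:sat} and~\ref{thm:approx}, it suffices to find a totally real concordance from $X$ to $Y$. Give $\R\times\R^3$ its integrable cylindrical complex structure, and let $C$ be a smooth concordance from $X$ to $Y$. Its ends are Lagrangian, and hence totally real. After a compactly supported perturbation, $C$ has finitely many complex points, each elliptic or hyperbolic. Call such a point positive or negative according to whether the complex orientation there agrees with that of $C$. Let $I_\pm$ be the number of elliptic points minus the number of hyperbolic points of the given sign.

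Let $\tau$ be the tangent field of the knots at the two ends. Lai's index formulas (see \cite{For92}) read
\[
  I_++I_-=\chi(C)+e,\qquad I_+-I_-=c.
\]
Here $e$ is the normal Euler number of $C$ relative to the framing $i\tau$, and $c$ is the first Chern number of the ambient tangent bundle over $C$ relative to the frame $(\partial_t,\tau)$. The framing $i\tau$ is the contact framing, so $e=\pm(\tb(Y)-\tb(X))=0$. Likewise, $c=\pm(r(Y)-r(X))=0$. As $\chi(C)=0$, we get $I_+=I_-=0$.

By the cancellation theorem of Eliashberg and Harlamov (see again \cite{For92}), an elliptic point and a hyperbolic point of the same sign can be removed by an isotopy supported near an arc that joins them. Doing this repeatedly makes $C$ totally real.
\end{proof}

The next lemma records that the stabilizations can be reused.

\begin{lemma}\label{lem:reuse}
Suppose that $S^kX\preceq S^kY$ and that $Z=S^k(Z_0)$. Then, for every $m\geq1$,
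\[
  X^{\# m}\cs Z\preceq Y^{\# m}\cs Z.
\]
\end{lemma}

\begin{proof}
For any Legendrian knot $Q$, Equation~\eqref{eq:shift} and Theorem~\ref{thm:sat} give
\[
  X\cs Q\cs Z=S^kX\cs Q\cs Z_0\preceq S^kY\cs Q\cs Z_0=Y\cs Q\cs Z.
\]
Apply this with $Q=X^{\#(m-j)}\cs Y^{\#(j-1)}$ for $j=1,\dots,m$, and use transitivity.
\end{proof}

\subsection{Proof of the flexibility and non-regularity}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
Let $V=S(V_0)$ and $E$ be as in Proposition~\ref{prop:E}. Since $V\preceq E$, these knots are smoothly concordant and have the same classical invariants. By Lemma~\ref{lem:stab}, for all sufficiently large $m$,
\[
  S^mE\preceq S^mV,\qquad S^mA_-\preceq S^mA_+.
\]
By \eqref{eq:shift}, we also have
\[
  A_-^{\# m}=S^m(A_0^{\# m}),\qquad V^{\# m}=S^m(V_0^{\# m}).
\]
It follows that
\[
  A_-^{\# m}\cs E^{\# m}
  \ \preceq\ A_-^{\# m}\cs V^{\# m}
  \ \preceq\ A_+^{\# m}\cs V^{\# m}
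  \ \preceq\ A_+^{\# m}\cs E^{\# m}.
\]
The first relation is Lemma~\ref{lem:reuse} with $k=m$ and $Z=A_-^{\# m}$. The second is the same lemma with $Z=V^{\# m}$. The third follows from $V\preceq E$ by applying Theorem~\ref{thm:sat} to one summand at a time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:grid}(4), there are smoothly isotopic Legendrian knots $K$ and $K'$ such that $\tb-r=3$ for $K$, $\tb-r=7$ for $K'$, and $\lam^+(K)\neq0$. Choose $a\geq0$ and $b\geq1$ so that
\[
  A_+=S_-^aK\qquad\text{and}\qquad A_-=S_-^bS_+^2K'
\]
have the same $\tb$. Both have $\tb-r=3$, so their rotation numbers also agree. The knot $A_-$ is of the form $S(A_0)$, and $\lam^+(A_+)\neq0$ by Theorem~\ref{thm:grid}(1).

For large $m$, set
\[
  \Lambda_\pm=(A_\pm\cs E)^{\# m}.
\]
These two knots are smoothly isotopic, and $\Lambda_-\preceq\Lambda_+$ by Theorem~\ref{thm:flex}. Different values of $m$ give different knot types, since the genus is additive.

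By \eqref{eq:shift}, the knot $\Lambda_-$ is a positive stabilization. Parts (1) and (2) of Theorem~\ref{thm:grid} therefore give
\[
  \lam^+(\Lambda_-)=0,\qquad\lam^+(\Lambda_+)\neq0.
\]
Theorem~\ref{thm:rigid} now shows that there is no regular concordance from $\Lambda_-$ to $\Lambda_+$. Theorem~\ref{thm:grid}(3) shows that $\Lambda_+\not\preceq\Lambda_-$.
\end{proof}

\subsection{Concordances in both directions}

Our last construction moves a companion knot from one connected summand to another. As in \cite{DG25}, we use Whitehead doubles to pass from stabilized knots to fillable ones.

Let $W(X)$ be the Legendrian Whitehead double of $X$. Its smooth type depends only on the smooth type of $X$ and on $\tb(X)$. It has genus one and $\tb=1$, so it is prime and, by the Bennequin inequality, undestabilizable. It bounds an exact Lagrangian surface \cite{BST15}. If $X$ is an unknot with $r(X)\neq0$, then the only Chekanov polynomial of $W(X)$ is
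\begin{equation}\label{eq:chekanov}
  t+t^{2r(X)}+t^{-2r(X)};
\end{equation}
see \cite{Fuc03, Siv11}.

We also need the theorem of Etnyre and Honda \cite{EH03}: the Legendrian prime summands of a Legendrian knot are unique up to permuting them and moving stabilizations as in \eqref{eq:shift}. In particular, if all the summands are undestabilizable, then they are unique up to order.

\begin{proof}[Proof of Theorem~\ref{thm:mutual}]
Let $B$ be a Legendrian $m(9_{46})$ with $U\preceq B$ \cite{Cha15}. By Lemma~\ref{lem:stab}, there is a $k$ with $S^kB\preceq S^kU$. For $1\leq j\leq N$, let
\[
  P_j=W\bigl(S_+^{k+N+j}S_-^{k+N-j}U\bigr),\qquad
  P_j'=W\bigl(S_+^{k+N+j}S_-^{k+N-j}B\bigr).
\]
Theorem~\ref{thm:sat} gives $P_j\preceq P_j'\preceq P_j$. Define
\[
  \Lambda_i=P_1\cs\cdots\cs P_{i-1}\cs P_i'\cs P_{i+1}\cs\cdots\cs P_N.
\]
By Theorem~\ref{thm:sat} again, each $\Lambda_i$ is concordant both to and from $P_1\cs\cdots\cs P_N$. Hence $\Lambda_i\preceq\Lambda_j$ for all $i$ and $j$. Each $\Lambda_i$ is fillable, being a connected sum of fillable knots.

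All of the companions have $\tb=-1-2k-2N$. So the knots $P_j$ share one smooth type, as do the knots $P_j'$, and the $\Lambda_i$ are smoothly isotopic. The two types of summand are different: $P_j$ is a twist knot, whereas the exterior of $P_j'$ contains an essential torus. By the theorem of Etnyre and Honda, the Legendrian isotopy class of $\Lambda_i$ thus determines the collection $\{P_j\mid j\neq i\}$.

The companion of $P_j$ has rotation number $2j$, so by \eqref{eq:chekanov}, no two of the $P_j$ are Legendrian isotopic. Therefore $\Lambda_i$ determines $i$.
\end{proof}

\begin{thebibliography}{JPSWW23}

\bibitem[BLW22]{BLW22} J.~A. Baldwin, T.~Lidman, and C.-M.~M. Wong, \emph{Lagrangian cobordisms and Legendrian invariants in knot Floer homology}, Michigan Math. J. \textbf{71} (2022).

\bibitem[BS21]{BS21} J.~A. Baldwin and S.~Sivek, \emph{On the equivalence of contact invariants in sutured Floer homology theories}, Geom. Topol. \textbf{25} (2021).

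\bibitem[BVV13]{BVV13} J.~A. Baldwin, D.~S. Vela-Vick, and V.~V\'ertesi, \emph{On the equivalence of Legendrian and transverse invariants in knot Floer homology}, Geom. Topol. \textbf{17} (2013).

\bibitem[BO01]{BO01} M.~Boileau and S.~Orevkov, \emph{Quasi-positivit\'e d'une courbe analytique dans une boule pseudo-convexe}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{332} (2001).

\bibitem[BST15]{BST15} F.~Bourgeois, J.~M. Sabloff, and L.~Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem[Cas26]{Cas26} R.~Casals, \emph{Decomposable concordances induce closed immersions}, arXiv:2611.03448.

\bibitem[Cha10]{Cha10} B.~Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem[Cha15]{Cha15} B.~Chantraine, \emph{Lagrangian concordance is not a symmetric relation}, Quantum Topol. \textbf{6} (2015).

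\bibitem[CET21]{CET21} J.~Conway, J.~B. Etnyre, and B.~Tosun, \emph{Symplectic fillings, contact surgeries, and Lagrangian disks}, Int. Math. Res. Not. (2021).

\bibitem[CNS16]{CNS16} C.~Cornwell, L.~Ng, and S.~Sivek, \emph{Obstructions to Lagrangian concordance}, Algebr. Geom. Topol. \textbf{16} (2016).

\bibitem[Dim24]{Dim24} G.~Dimitroglou Rizell, \emph{Lagrangian approximation of totally real concordances}, arXiv:2408.16614.

\bibitem[DG24]{DG24} G.~Dimitroglou Rizell and R.~Golovko, \emph{Instability of Legendrian knottedness, and non-regular Lagrangian concordances of knots}, arXiv:2409.00290.

\bibitem[DG25]{DG25} G.~Dimitroglou Rizell and R.~Golovko, \emph{Non-regular Lagrangian concordances between Lagrangian fillable Legendrian knots}, preprint, 2025.

\bibitem[EF09]{EF09} Y.~Eliashberg and M.~Fraser, \emph{Topologically trivial Legendrian knots}, J. Symplectic Geom. \textbf{7} (2009).

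\bibitem[EGL20]{EGL20} Y.~Eliashberg, S.~Ganatra, and O.~Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).

\bibitem[EG22]{EG22} J.~B. Etnyre and M.~Golla, \emph{Symplectic hats}, J. Topol. \textbf{15} (2022).

\bibitem[EH03]{EH03} J.~B. Etnyre and K.~Honda, \emph{On connected sums and Legendrian knots}, Adv. Math. \textbf{179} (2003).

\bibitem[EH05]{EH05} J.~B. Etnyre and K.~Honda, \emph{Cabling and transverse simplicity}, Ann. of Math. (2) \textbf{162} (2005).

\bibitem[For92]{For92} F.~Forstneri\v{c}, \emph{Complex tangents of real surfaces in complex surfaces}, Duke Math. J. \textbf{67} (1992).

\bibitem[Fuc03]{Fuc03} D.~Fuchs, \emph{Chekanov--Eliashberg invariant of Legendrian knots: existence of augmentations}, J. Geom. Phys. \textbf{47} (2003).

\bibitem[GJ19]{GJ19} M.~Golla and A.~Juh\'asz, \emph{Functoriality of the EH class and the LOSS invariant under Lagrangian concordances}, Algebr. Geom. Topol. \textbf{19} (2019).

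\bibitem[Gol26]{Gol26} R.~Golovko, \emph{Non-decomposable Lagrangian endoconcordances and Khovanov homology}, arXiv:2608.27316.

\bibitem[Gua26]{Gua26} R.~Guadagni, \emph{Non-decomposable cobordisms via Lagrangian moves}, arXiv:2609.35048.

\bibitem[JPSWW23]{JPSWW23} M.~Jubeir, I.~Petkova, N.~Schwartz, Z.~Winkeler, and C.-M.~M. Wong, \emph{Spectral GRID invariants and Lagrangian cobordisms}, arXiv:2303.16130.

\bibitem[Juh16]{Juh16} A.~Juh\'asz, \emph{Cobordisms of sutured manifolds and the functoriality of link Floer homology}, Adv. Math. \textbf{299} (2016).

\bibitem[JM16]{JM16} A.~Juh\'asz and M.~Marengon, \emph{Concordance maps in knot Floer homology}, Geom. Topol. \textbf{20} (2016).

\bibitem[JZ20]{JZ20} A.~Juh\'asz and I.~Zemke, \emph{Contact handles, duality, and sutured Floer homology}, Geom. Topol. \textbf{24} (2020).

\bibitem[LOSS09]{LOSS09} P.~Lisca, P.~Ozsv\'ath, A.~I. Stipsicz, and Z.~Szab\'o, \emph{Heegaard Floer invariants of Legendrian knots in contact three-manifolds}, J. Eur. Math. Soc. \textbf{11} (2009).

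\bibitem[Mal04]{Mal04} A.~V. Malyutin, \emph{Twist number of (closed) braids}, Algebra i Analiz \textbf{16} (2004).

\bibitem[MZ21]{MZ21} M.~Miller and I.~Zemke, \emph{Knot Floer homology and strongly homotopy-ribbon concordances}, Math. Res. Lett. \textbf{28} (2021).

\bibitem[NOT08]{NOT08} L.~Ng, P.~Ozsv\'ath, and D.~Thurston, \emph{Transverse knots distinguished by knot Floer homology}, J. Symplectic Geom. \textbf{6} (2008).

\bibitem[OST08]{OST08} P.~Ozsv\'ath, Z.~Szab\'o, and D.~Thurston, \emph{Legendrian knots, transverse knots and combinatorial Floer homology}, Geom. Topol. \textbf{12} (2008).

\bibitem[Pla18]{Pla18} O.~Plamenevskaya, \emph{Braid monodromy, orderings and transverse invariants}, Algebr. Geom. Topol. \textbf{18} (2018).

\bibitem[Rud83]{Rud83} L.~Rudolph, \emph{Algebraic functions and closed braids}, Topology \textbf{22} (1983).

\bibitem[Siv11]{Siv11} S.~Sivek, \emph{A bordered Chekanov--Eliashberg algebra}, J. Topol. \textbf{4} (2011).

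\bibitem[V\'er08]{Ver08} V.~V\'ertesi, \emph{Transversely nonsimple knots}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem[Zem19]{Zem19} I.~Zemke, \emph{Knot Floer homology obstructs ribbon concordance}, Ann. of Math. (2) \textbf{190} (2019).

\end{thebibliography}

\end{document}
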